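\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{remark}[teor]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cc}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Infinite growth of Sobolev norms for the quintic and higher power\\ Schr\"odinger equations on $\T^2$}
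\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing Schr\"odinger equation on $\T^2$ with nonlinearity $|u|^{2q}u$. For every integer $q\ge2$ and every $1<s<2$ we construct a solution whose $H^s$ norm tends to infinity. Such solutions were known for the cubic equation, where the proof uses the integrability of the equation on the circle. We replace integrability by an infinite sequence of one-dimensional KAM tori, all lying on a common resonance, whose new modes have prescribed polynomial size. Energy reaches these modes along the stable manifolds of the tori.
\end{abstract}

\tableofcontents

\section{Introduction}

The conservation laws of a defocusing Schr\"odinger equation on a torus control the $H^1$ norm of a solution and no higher one. Bourgain \cite{B} asked whether an $H^s$ norm with $s>1$ can be unbounded along a single orbit. The results on this question are of two kinds.

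Those of the first kind give growth by a large but finite factor. The basic one is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and concerns the cubic equation on $\T^2$; see \cite{GK} for time estimates, \cite{GHHMP} for growth near finite gap tori and \cite{BGL} for equations with a potential. It was extended to the quintic equation by Haus and Procesi \cite{HP}, and to all odd powers by Guardia, Haus and Procesi \cite{GHP}. In these works the datum depends on the factor.

Those of the second kind give unbounded orbits. They were obtained for modified cubic nonlinearities in \cite{H}, and on $\R\times\T^2$ in \cite{HPTV}. Recently Chen \cite{C1} solved Bourgain's problem for the cubic equation on $\T^2$, for every $s>1$; smooth examples are announced in \cite{C2}. Each stage of his construction converges to a solution depending on one space variable. These limits must be known for all times, and he controls them through the global Birkhoff coordinates of the cubic equation on the circle.

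No such coordinates are available for higher powers. For these equations the strongest results for $s>1$ that we know of are the finite growth theorems of \cite{HP,GHP}. We show that all of them have unbounded orbits.

\subsection{Main result}

Let $\T=\R/2\pi\Z$, let $q\ge2$ be an integer, and consider
\begin{equation}\label{NLS}
i\partial_tu=-\Delta u+|u|^{2q}u,\qquad x=(x_1,x_2)\in\T^2 .
\end{equation}
For $s\ge1$ this equation has a global flow on $H^s(\T^2)$, continuous with respect to the data \cite{BGT}.

\begin{teor}\label{main}
Let $q\ge2$ and $1<s<2$. Every neighborhood in $H^s(\T^2)$ of the constant $q^{-1/(2q)}$ contains a datum for which the solution of \eqref{NLS} satisfies
\[
\lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty .
\]
More precisely, there are integers $K_1<K_2<\cdots$ and times $T_i$ such that $K_i^s\,|\hat u(t,(K_i,0))|\ge1$ for all $t\ge T_i$.
\end{teor}

\paragraph{Comments to Theorem \ref{main}}
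\begin{itemize}
\item {\bf Scope.} The equation contains no potential and no external parameter. The result holds on $\T^d$ for every $d\ge2$, by taking solutions independent of $x_3,\dots,x_d$. We do not treat $s\ge2$, small data or smooth data, which are covered for the cubic equation in \cite{C1,C2}.
\item {\bf Relation with Chen's work.} The architecture of the proof is that of \cite{C1,C2}. A harmonic of a one-dimensional solution drives resonances along right triangles; weak auxiliary modes make the transverse amplitudes decay; and successive stages live on nested sublattices, so that earlier ones can be restored. What is new here is the construction of the one-dimensional solutions without integrability. We use no statement from those papers, and give our own finite model and approximation argument.
\item {\bf Relation with KAM theory.} Tori accumulating on a given torus are constructed in \cite{BB}, and sites are added infinitely many times, without external parameters, in \cite{BGR}. There the new amplitudes may be taken as small as the proof requires. Here a mode of frequency $N$ must have amplitude $N^{-s}$, with $s$ independent of the dimension of the torus, and all the tori must lie on one resonant hypersurface.
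\end{itemize}

\section{Heuristics and description of the paper}

We call \emph{axial} the functions that do not depend on $x_2$.

\paragraph{Step 1.} A wave of high frequency $n$ riding on an axial KAM torus oscillates with frequency $|n|^2+\Omega_\infty+O(n_1^{-2})$. If the torus has a harmonic with momentum $0$ and frequency exactly $\Omega_\infty$, then two orthogonal waves resonate with their sum. For waves of frequency $N$ and amplitude $\de=N^{-s}$ this interaction has strength $\de$. It dominates the correction $N^{-2}$ because $s<2$. Section \ref{sec:tori} defines such tori, which we call admissible.

\paragraph{Step 2.} In Section \ref{sec:KAM} we construct an admissible torus, and we show that modes of frequency $N$ and amplitude $\de$ can be added to any admissible torus. Now the correction $N^{-2}$ helps. It dominates the quartic interactions $\de^2$ because $s>1$, and it detunes the nontrivial quartic resonances.

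\paragraph{Step 3.} In Section \ref{sec:model} we find an orbit of the three-wave system which has a small $H^s$ norm initially and converges exponentially to axial modes of norm at least one. In Section \ref{sec:transfer} we lift it to a solution of \eqref{NLS} that starts near the old torus and converges to the new one.

\paragraph{Step 4.} In Section \ref{sec:proof} we superpose infinitely many such transfers. The KAM theorem that we use is proved in Appendix \ref{app}.

\section{Axial KAM tori}\label{sec:tori}

\subsection{Hamiltonian formalism}

All measures on tori are normalized. Put $f(u)=|u|^{2q}u$ and
\[
V=\partial_uf=(q+1)|u|^{2q},\qquad W=\partial_{\bar u}f,\qquad G=\partial_u\partial_{\bar u}f=q(q+1)|u|^{2q-2}u .
\]
Axial solutions solve $i\dot u=\partial_{\bar u}H$ with $H=\int|\partial_{x_1}u|^2+\frac1{q+1}|u|^{2q+2}$. We identify axial functions with their Fourier coefficients and use the phase space $\ell^1(\Z)$.

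For a finite set of sites $S\subset\Z$ we use variables $(\theta,y,z)\in\T^S\times\R^S\times\ell^1(\Z\setminus S)$. The vector field $X_F$ is $\dot\theta=\partial_yF$, $\dot y=-\partial_\theta F$, $i\dot z=\partial_{\bar z}F$. We write $D(\varsigma,r)$ for the complex domain $|\mathrm{Im}\,\theta_j|<\varsigma_j$, $|y|<r^2$, $\|z\|_{\ell^1},\|\bar z\|_{\ell^1}<r$, and $\av F$ for the average of a function over $\theta$. For a vector $k$, $\av k=(1+|k|^2)^{1/2}$. A monomial $e^{-ik\cdot\theta}y^mz^{l_+}\bar z^{l_-}$, with $l=l_+-l_-$, has
\[
\text{weight }\ 2|m|+|l_+|+|l_-|,\qquad\text{charge }\ \sum k_j+\sum l_n,\qquad\text{momentum }\ \sum jk_j+\sum nl_n .
\]
Here multi-indices are measured in $\ell^1$. A function is \emph{invariant} if its monomials have charge and momentum zero. We write $O_m$ for terms of weight at least $m$.

\begin{remark}\label{major}
Let $F_n$, $n\in\Z$, be holomorphic and bounded by $1$ on $D(\varsigma,r)$, and let $F_n$ contain only monomials of momentum $n$. By Cauchy's estimates and polarization, the coefficient of $e^{-ik\cdot\theta}$ in the part of degree $m$ in $(z,\bar z)$ is an $m$-linear form with entries at most $(e/r)^me^{-\sum\varsigma_j|k_j|}$. Thus $(F_n)_n$ is dominated, entry by entry, by a series of convolutions. On a smaller domain it is holomorphic with values in $\ell^1$. In $\ell^1$ and $\ell^2$ spaces with polynomial weights it obeys the same estimates as a power series in $z,\bar z$ with analytic coefficients. This applies to vector fields of bounded invariant functions, to the maps $\Phi$ below, and to $(D\Phi)^{-1}$, which is the symplectic adjoint of $D\Phi$.
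\end{remark}

\begin{defi}\label{def:KAM}
A \emph{KAM torus} is the image $\TT$ of $\{y=z=0\}$ under a real analytic symplectic chart $\Phi(\theta,y,z)$ of $\ell^1(\Z)$, bounded on some $D(\varsigma,r)$, with the following properties. The component $\Phi_n$ contains only monomials of charge $1$ and momentum $n$, and
\[
H\circ\Phi=\mathrm{const}+\omega\cdot y+\sum\Omega_n|z_n|^2+R,\qquad\sup_n|\Omega_n-n^2|<\infty,
\]
where $R=O_3$ is bounded and invariant. Moreover, with $\varphi=\sum_n\Phi_n$:
\begin{itemize}
\item[(M)] There are $\gamma,m_0>0$ such that $|k\cdot\omega+l\cdot\Omega|\ge\gamma\av k^{-m_0}$ for all $(k,l)\ne0$ of charge and momentum zero with $|l|\le3$.
\item[(P)] For large $|n|$ the function $P_n=\partial_{z_n}\varphi(\cdot,0,0)$ has a continuous logarithm on $\T^S$, and $|P_n|$ is bounded below uniformly.
\end{itemize}
\end{defi}

By (M), two steps of Birkhoff normal form bring $R$ to the form
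\begin{equation}\label{NF}
R=\tfrac12Ay\cdot y+\sum(B_n\cdot y)|z_n|^2+R_4(\theta,z)+O_5,
\end{equation}
with $R_4$ quartic in $(z,\bar z)$. These steps fix the torus, and they change $P_n$ by $o(1)$ as $|n|\to\infty$. We always assume \eqref{NF}. We write $\frac12\sum C_{nm}|z_n|^2|z_m|^2$, with $C$ symmetric, for the part of $\av{R_4}$ that depends only on the actions.

A function of $\theta$ is also regarded as a function of $(\theta,x_1)$, by multiplying each harmonic of momentum $j$ by $e^{ijx_1}$. With this convention $U=\varphi(\cdot,0,0)$ parametrizes $\TT$.

\subsection{The high normal modes}

Let $\pp$ and $\ff$ be the derivations that multiply a monomial by its momentum and by $k\cdot\omega+l\cdot\Omega$, respectively. Since $\Phi$ maps solutions to solutions,
\begin{equation}\label{conj}
(\ff-\pp^2)\varphi+iX_R\varphi=f(\varphi).
\end{equation}
Let $\VV$ be the part of $V(\varphi)$ of momentum zero, $\VV_0=\VV(\cdot,0,0)$ and $V^\perp=V(U)-\VV_0$. Define $\Omega_\infty$, $B_\infty$, $C_m$, $\cc$ and $\kappa$ by
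\begin{gather*}
\av\VV=\Omega_\infty+B_\infty\cdot y+\sum C_m|z_m|^2+O_3,\\
\cc=\tfrac14\av{(V^\perp)^2}-\tfrac12\av{|W(U)|^2},\qquad\kappa=\tfrac12q^2(q+1)\av{|U|^{2q-2}}>0 .
\end{gather*}
By (M) there is an invariant function $p(\theta)=e^{i\psi(\theta)}$, with $\psi$ real and $\av\psi=0$, such that $\ff p=(\VV_0-\Omega_\infty)p$. Let $\chi_1(\theta),\chi_2(\theta)$ have no part of momentum zero and solve $-2\pp\chi_1=V^\perp$ and $2\pp\chi_2=(\ff-\pp^2)\chi_1$. Then $g_n=\exp(\chi_1/n+\chi_2/n^2)$ satisfies
\begin{equation}\label{quasi}
(\ff-2n\pp-\pp^2-V^\perp)g_n=n^{-2}\big[(\ff-\pp^2)\chi_2-\tfrac14(V^\perp)^2+O(n^{-1})\big]g_n .
\end{equation}

\begin{lem}\label{high}
Let $Q_n=\partial_{z_n}\bar\varphi(\cdot,0,0)$. After multiplying each $z_n$ by a constant phase, the following holds as $|n|\to\infty$.
\begin{itemize}
\item[(i)] $\Omega_n=n^2+\Omega_\infty+\cc n^{-2}+O(n^{-3})$. On a fixed strip, $P_n=p+O(n^{-1})$ and $Q_n=O(n^{-2})$.
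\item[(ii)] $B_n\to B_\infty$, $\ \sup_{m\ne n}|C_{nm}-C_m|\to0$ and $C_{nn}-C_n\to-\kappa$. By the symmetry of $C_{nm}$, the sequence $C_m$ has a limit $C_\infty$.
\end{itemize}
\end{lem}

\begin{proof}
The Taylor coefficients of $\varphi$ and $R$ of a given degree are bounded on a strip, uniformly in the sites. We shrink the strip finitely many times.

(i) By \eqref{conj},
\[
(\Omega_n+\ff-(n+\pp)^2)P_n=VP_n+WQ_n,\qquad-(\Omega_n+\ff+(n+\pp)^2)Q_n=VQ_n+\overline WP_n .
\]
The second equation gives $Q_n=-\overline WP_n/(2n^2)+O(n^{-3})$. Put $P_n=pg_n\rho$ and $c'=\Omega_n-n^2-\Omega_\infty$. By \eqref{quasi},
\[
(c'+\ff-2n\pp-\pp^2)\rho-2(\pp\log g_n)\pp\rho=n^{-2}E\rho+O(n^{-3}),
\]
where $E(\theta)$ is independent of $n$ and $\av E=\cc$. Inverting $2n\pp$ three times shows that the part of $\rho$ of nonzero momentum is $O(n^{-3})$. The parts $\rho_0,E_0$ of momentum zero therefore satisfy $(c'+\ff)\rho_0=n^{-2}E_0\rho_0+O(n^{-3})$.

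By (P) we may divide by $\rho_0$, and $\av{\ff\log\rho_0}=0$. This gives $c'=\cc n^{-2}+O(n^{-3})$. Then $\ff\rho_0=O(n^{-2})$, so $\rho_0$ is constant up to $O(n^{-2})$ by (M). The constant has modulus $1+O(n^{-1})$, because $\int(|P_n|^2-|Q_n|^2)\,dx_1=1$ for a symplectic chart.

(ii) It suffices to argue along sequences with $|n|\to\infty$ and $m\neq n$, where $m$ is constant or $|m|\to\infty$, and along which all coefficients converge. Put $P=\partial_{z_n}\varphi$ and $Q=\partial_{z_n}\bar\varphi$, and keep only the coefficients of $1,y,z_m,\bar z_m,|z_m|^2$.

In \eqref{conj} the coefficients of $X_R\varphi$ and $f(\varphi)$ are bounded. So a fixed harmonic $e^{-ik\cdot\theta}$, of momentum $j$, survives in the limit only if its symbol in \eqref{conj} stays bounded. Up to bounded terms, this symbol is
\begin{itemize}
\item in $P$: $-2nj$ for $1,y,|z_m|^2$; $\ -2(n+j)(m+j)$ for $z_m$; $\ 2(n-m)(m-j)$ for $\bar z_m$;
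\item in $Q$: $2(n+j)(m-n)$ for $\bar z_m$, and at most $-n^2$ otherwise.
\end{itemize}
Hence in the limit $Q=0$ and $P$ has momentum zero. If $|m|\to\infty$, then $P$ has no terms in $z_m$ or $\bar z_m$.

Now differentiate \eqref{conj} in $z_n$ and take the part of momentum zero. The terms of $R$ of the form $yz_n|z_m|^2$ or $y^2z_n$ carry harmonics of momentum $-n$, so they tend to zero. The $z_{n'}$ and $\bar z_{n'}$ components of $\partial_{z_n}X_R$ are multiplied by $P_{n'}$ and $\overline{Q_{n'}}$, so by (i) only the $z_n$ component contributes. In the limit,
\[
(\Omega_\infty+\ff)P+i(Ay+B_m|z_m|^2)\cdot\partial_\theta p+(B_n\cdot y+c(\theta)|z_m|^2)p=\VV P,\qquad\av c=C_{nm}.
\]
Divide by $P$ and average the coefficients of $y$ and $|z_m|^2$. The terms $\ff\log P$ and $\partial_\theta\log p$ drop out. This gives the first two limits.

For the third, consider the coefficient of $z_n^2\bar z_n$ in \eqref{conj}. The coefficients of $\bar z_n$, $z_n^2$, $\bar z_n^2$ and $z_n\bar z_n^2$ in $\varphi$ have symbols of size $n^2$ and vanish in the limit. The coefficient $\phi$ of $z_n^2\bar z_n$ has momentum zero in the limit. By Taylor's formula, the coefficient of $z_n^2\bar z_n$ in $f(\varphi)$ is then
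\[
V(U)\phi+\big(V_{11}-\tfrac12\partial_u^2\partial_{\bar u}f(U)\big)p,
\]
where $V_{11}$ is the coefficient of $|z_n|^2$ in $V(\varphi)$. Dividing by $p$ and averaging as before gives $C_{nn}-C_n\to-\kappa$.
\end{proof}

\subsection{Admissible tori}

Write $\one=(1,\dots,1)$ and $\tom=\omega-\Omega_\infty\one$.

\begin{defi}
A KAM torus is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\cc\ne0$.
\item[(A2)] The map $Jy=Ay-(B_\infty\cdot y)\one$ is invertible.
\item[(A3)] There is $k_*\in\Z^S$, of charge $1$ and some momentum $d$, with $k_*\cdot\tom=d^2$ and $\Gamma:=\av{G(U)\bar pe^{ik_*\cdot\theta}}\ne0$.
\item[(A4)] $\mathrm{dist}(k\cdot\omega,\Z)\ge\gamma\av k^{-m_0}$ for all $k\ne0$ of charge zero, for some $\gamma,m_0>0$.
\end{itemize}
\end{defi}

The Galilean transformation $u\mapsto e^{-idx_1}u$ preserves these conditions and reduces us to $d=0$. We assume $d=0$ except in Section \ref{sec:base}. By (A3) and (A4), $\mathrm{dist}(k\cdot\tom,\Z)\ge c\av k^{-m_0}$ for every $k\notin\Z k_*$.

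\section{Construction of admissible tori}\label{sec:KAM}

\subsection{Adding high modes}

\begin{prop}\label{add}
Let $\TT$ be admissible. Let $\Lambda_0\subset\Z\setminus\{0\}$ be a finite set with
\begin{equation}\label{spread}
\Big(\sum_{j\in\Lambda_0}j\Big)^2>2\sum_{j\in\Lambda_0}j^2,
\end{equation}
and let $I_j>0$ for $j\in\Lambda_0$. Put $\de=N^{-s}$ with $s>1$. For all large $N$ there is an admissible torus $\TT'$ with sites $S'=S\cup N\Lambda_0$. In the chart of $\TT$ it is given by
\begin{equation}\label{newtorus}
\theta=\theta'_S+o(1),\qquad y=O(\de^2),\qquad z=\de\sum_{j\in\Lambda_0}\sqrt{I_j}\,e^{-i\theta'_{Nj}}\mathbf e_{Nj}+o(\de)
\end{equation}
as $N\to\infty$, uniformly for $\theta'$ in a fixed strip around $\T^{S'}$. Its frequencies are $\omega'_S=\omega+O(\de^2)$ and $\omega'_{Nj}=\Omega_{Nj}+O(\de^2)$.
\end{prop}

\begin{proof}
We call $K\in N\Lambda_0$ the new sites. Put $\widetilde\Omega_n=\Omega_n-n^2-\Omega_\infty$. The divisor of an invariant monomial equals $k\cdot\tom+\sum l_n(n^2+\widetilde\Omega_n)$.

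\medskip\noindent\emph{Step 1: partial normal form.} Consider a monomial of $R_4$ that has at least two factors at new sites, has $|k|\le(\log N)^2$, and is not a function of the actions. We claim that its divisor is at least $cN^{-2}$ in modulus. If it contains a factor $|z_n|^2$, this follows from (M). Suppose it does not.

If one of the four sites is at most $N^{1/4}$ in modulus, the signed momenta of the other three are $N(a,b,-a-b)+O(N^{1/4})$ with nonzero integers $a,b$. The leading part of the divisor is $N^2(\pm a^2\pm b^2\pm(a+b)^2)$. It vanishes only when there is a factor $|z_K|^2$.

If all four sites exceed $N^{1/4}$, the divisor belongs to $k\cdot\tom+\Z+O(N^{-1/2})$. So we may assume that $k\in\Z k_*$ and $\sum l_nn=\sum l_nn^2=0$. Two signs of each kind would force a factor $|z_n|^2$. Hence the sites satisfy $n_4^2=n_1^2+n_2^2+n_3^2$. By Lemma \ref{high} the divisor is
\[
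\pm\cc\,(n_1^{-2}+n_2^{-2}+n_3^{-2}-n_4^{-2})(1+o(1)).
\]
The bracket is at least $\frac89(n_1^{-2}+n_2^{-2}+n_3^{-2})\ge cN^{-2}$. This proves the claim.

Rescale $z\to\de z$, $y\to\de^2y$, $H\to\de^{-2}H$. We remove these monomials by the flow of a Hamiltonian of size $O(\de^2N^2)=o(1)$. Those with $|k|>(\log N)^2$ are negligible. Then we introduce parameters $\xi\in\R^{S'}$ by $y\to\xi_S+y$ and $z_K=\sqrt{\xi_K+y_K}\,e^{-i\theta_K}$. Up to a constant, the Hamiltonian becomes
\begin{equation}\label{param}
\big((\omega,\Omega_K)+\de^2\mathbf A\xi\big)\cdot y+\sum_{n\notin S'}(\Omega_n+\de^2\mathbf B_n\cdot\xi)|z_n|^2+\de^2\mathcal Q+o(\de^2),
\end{equation}
where
\[
\mathbf A=\begin{pmatrix}A&B_{K'}\\B_K^\top&C_{KK'}\end{pmatrix},\qquad\mathbf B_n=(B_n,C_{nK}).
\]
Here $\mathcal Q$ is the sum of $\frac12\mathbf Ay\cdot y+\sum(\mathbf B_n\cdot y)|z_n|^2$ and of terms of degree at least three in $z$. Thus $\mathcal Q=O(r^3)$ on $D(\varsigma,r)$. All terms are analytic in $\xi$, and all bounds are uniform in $N$.

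\medskip\noindent\emph{Step 2: the twist.} By Lemma \ref{high}, $\mathbf B_n$ tends to $\mathbf B_\infty=(B_\infty,C_K)$ as $|n|\to\infty$, and
\begin{equation}\label{twist}
\mathbf J:=\mathbf A-\one\mathbf B_\infty^\top=\begin{pmatrix}J&(B_\infty-C_\infty\one)\one^\top\\0&-\kappa\,\mathrm{Id}\end{pmatrix}+o(1).
\end{equation}
So $\mathbf J$ has a bounded inverse. Also $\mathbf B_n-\mathbf B_\infty=(B_n-B_\infty,(C_n-C_\infty)\one)+o(1)$, uniformly in $n\notin S'$.

Fix a small $\varrho>0$, then $\gamma_0\ll\varrho$, then $r\ll\gamma_0$. Apply Theorem \ref{KAM} to \eqref{param} with $\gamma=\gamma_0\de^2$ and $m_0=|S'|+6$. The final frequencies $\omega^f(\xi),\Omega^f_n(\xi)$ differ from those in \eqref{param} by $o(\de^2)$ in the Lipschitz norm. Put $\Omega^f_\infty=\limsup_n(\Omega_n^f-n^2)$ and define $\nu$ by
\[
\omega^f-\Omega^f_\infty\one=(\omega,\Omega_K)-\Omega_\infty\one+\de^2\nu .
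\]
Then $\nu=\mathbf J\xi+o(1)$ in the Lipschitz norm, and we use $\nu$ as the parameter. We restrict it to the ball $\Pi$ of radius $\varrho$ around $(0,-\kappa I)$ \emph{in the hyperplane} $k_*\cdot\nu=0$. The final divisor of a pair $(k,l)$ of charge and momentum zero is
\[
D(\nu)=D^0+\de^2\Big(k\cdot\nu+\sum l_n\beta_n(\nu)\Big),\qquad\beta_n(\nu)=\beta_n'\cdot\nu_S+\beta_n''\sum_K\nu_K+o(1).
\]
Here $D^0$ is computed with the frequencies of $\TT$, and $o(1)$ is in the Lipschitz norm, uniformly in $n$. The coefficients $\beta_n',\beta_n''$ are independent of $N$ and tend to zero as $|n|\to\infty$.

\medskip\noindent\emph{Step 3: transversality.} Let $|l|\le3$. Call $(k,l)$ \emph{transversal} if the difference quotients of $D$ along some fixed direction in the hyperplane are at least $c\de^2$. We claim that every $(k,l)\ne0$ is transversal or has $|k|<K_0$ and $|D^0|\ge cN^{-2}$. The constants $c,K_0$ are independent of $N,\varrho,\gamma_0$.

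Write $k=(k_S,k_{\rm new})$. The charge of $k$ is at most $3$ in modulus and that of $k_*$ is $1$. So $\mathrm{dist}(k,\R k_*)\ge c|k|-C$, and $(k,l)$ is transversal when $|k|\ge K_0$. It is also transversal when $k_{\rm new}\notin\Z\one$, by a direction $\mathbf e_K-\mathbf e_{K'}$. Let now $|k|<K_0$ and $k_{\rm new}=m\one$, with $m\ge0$ without loss of generality. If $m=0$, then $|D^0|\ge c$ by (M).

Let $m>0$, and choose $n_0$ so that $|\beta_n''|<1/6$ for $|n|>n_0$. If all sites of $l$ exceed $n_0$ in modulus, the direction $\mathbf e_K$ gives transversality. Otherwise at most two factors have sites beyond $n_0$. If $|D^0|\le1$, these factors must cancel the momentum $\mathcal P=m\sum K$ and the energy $\mathcal E=m\sum K^2$ up to $O(1)$. By \eqref{spread}, $\mathcal P^2\geq(2+c)\mathcal E$. So there are exactly two such factors and they have opposite signs. Their sites satisfy $n'-n=\mathcal P+O(1)$ and $n'^2-n^2=\mathcal E+O(1)$, and both have size comparable to $N$. Hence
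\[
D^0=\Theta+\cc\Big(m\sum K^{-2}+n^{-2}-n'^{-2}\Big)+O(N^{-3}),
\]
where $\Theta$ takes finitely many values modulo $\Z$. Since $|n'|>|n|$, the bracket is at least $cN^{-2}$. The claim follows.

\medskip\noindent\emph{Step 4: choice of the parameter.} Since $N^{-2}\gg\de^2$, only transversal pairs can violate the Melnikov conditions. For each of them the set $\{|D|<t\de^2\}$ has relative measure at most $Ct/\varrho$ in $\Pi$.

Fix $k$, of momentum $j$, and count the $l$ for which $|D|\le1$ somewhere in $\Pi$. For $|l|\le2$ the momentum leaves at most one free site, and $\sum l_nn^2$ is a nonconstant integer polynomial in it. This gives at most $C\av k$ choices, uniformly in $N$. So the conditions of Theorem \ref{KAM} remove a proportion $C\gamma_0/\varrho<1/2$ of $\Pi$.

For $|l|=3$ there are at most $C_N\av k^4$ choices. This is clear if the signs are equal. Otherwise $n_1+n_2-n_3=\mp j$ gives $n_1^2+n_2^2-n_3^2=j^2-2(n_1\pm j)(n_2\pm j)$, and both factors are nonzero. Hence almost every $\nu$ satisfies (M) with some constant. In the same way almost every $\nu$ satisfies (A4), because a vector $k\ne0$ of charge zero is not parallel to $k_*$. Fix such a $\nu$. Letting $\varrho\to0$ slowly with $N$, we obtain \eqref{newtorus}.

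\medskip\noindent\emph{Step 5: admissibility.} In unscaled variables the new chart has $U'=U(\theta'_S)+o(1)$, and $P'_n=p(\theta'_S)+o(1)$ for all large $|n|$. This gives (P). Lemma \ref{high} then applies to $\TT'$. It shows that $\Omega_\infty'=\Omega^f_\infty$ and that $p'=p+o(1)$ up to a constant phase. So $\cc'=\cc+o(1)$ and $|\Gamma'|=|\Gamma|+o(1)$. Together with $k_*\cdot\nu=0$, this gives (A1) and (A3).

In scaled variables the new remainder is $\de^2(\mathcal Q+o(1))$, and its terms of type $yz$ are $o(\de^2)$. In passing to \eqref{NF}, every correction to the averaged coefficients of $y^2$ and $y|z_n|^2$ contains one such term. It involves only divisors with $|l|=1$, which are at least $\gamma_0\de^2\av k^{-m_0}$. Hence $J'=\de^2(\mathbf J+o(1))$, and (A2) holds.
\end{proof}

\subsection{The first torus}\label{sec:base}

\begin{prop}\label{base}
There are admissible tori arbitrarily close in $H^2(\T)$ to the circle of constants of modulus $q^{-1/(2q)}$.
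\end{prop}

\begin{proof}
Near the constants of modulus $\sqrt\rho$, eliminate the zero mode by means of the mass and diagonalize the blocks $\{n,-n\}$, as in \cite{FGL}. One obtains a KAM torus with $S=\{0\}$ and
\[
\omega=\rho^q,\qquad\Omega_n=\rho^q+\la_n,\qquad\la_n=|n|\sqrt{n^2+2\alpha},\qquad\alpha=q\rho^q .
\]
Condition (M) holds because $\la_{n+m}-\la_n-\la_m\ge c$ for $n,m>0$. Moreover $\tom=-\alpha$, $\cc=-\alpha^2/2$ and $J=-q^2\rho^{q-1}$. All estimates are uniform for $\alpha$ near $1$. Only (A3) is missing, and we add three sites to obtain it.

\medskip\noindent\emph{The sites.} If $v,v'$ is a basis of $\Z^2$, then $K_1=v\cdot v'$, $K_2=|v|^2-K_1$, $K_3=|v'|^2-K_1$ satisfy
\begin{equation}\label{one}
K_1K_2+K_2K_3+K_3K_1=1 .
\end{equation}
Take $v=(m,a+tm)$ and $v'=(n,b+tn)$ with $mb-na=1$, and put $N=t^2$. Then $K=N\hat K+O(\sqrt N)$ with $\hat K=(mn,m(m-n),n(n-m))$. These directions give infinitely many points of the conic $\sum_{g<h}\hat K_g\hat K_h=0$. We fix one such that:
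\begin{itemize}
\item[(B1)] $k\cdot\hat K\ne0$ for $0<|k|\le700$;
\item[(B2)] $\sum k_g\hat K_g^2\ne\pm(k\cdot\hat K)^2$ for $2\le|k|\le700$, $k\ne\pm\one$;
\item[(B3)] $\dfrac{\hat K_h+\hat K_g}{\hat K_g^2(\hat K_h-\hat K_g)}-\dfrac2{\hat K_h^2}-\dfrac1{\hat K_i^2}\ne0$ whenever $\{g,h,i\}=\{1,2,3\}$.
\end{itemize}
Each condition excludes finitely many points. Indeed, an identity on the conic in (B2) forces $k_g=\pm k_g^2$ and the equality of the products $k_gk_h$. The function in (B3) has a pole at $\hat K_h=\hat K_g$.

Put $d=K_1+K_2+K_3$ and $k_*=(-2,1,1,1)$. Choose $\alpha$ so that $\sum\la_{K_g}=d^2+\alpha$, which is the relation in (A3) at zero amplitude. By \eqref{one} there is such an $\alpha$, with $2\alpha-2=-\cc\sum K_g^{-2}+O(N^{-3})$. Note that $\la_d^2=(d^2+\alpha)^2-\alpha^2$.

We now repeat the proof of Proposition \ref{add}, with $N$ large and fixed and with $\de\to0$. We center $\Pi$ at the point of the hyperplane $k_*\cdot\nu=0$ where $\nu_K=-\kappa$. As $N$ is fixed, in Steps 1 and 3 it suffices that the relevant divisors do not vanish.

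\medskip\noindent\emph{Step 1.} The only new case is a monomial $z_{n_1}z_{n_2}z_{n_3}\bar z_{n_4}$ with four high sites. Its divisor is $2\alpha-2(n_1n_2+n_2n_3+n_3n_1)+O(N^{-1/2})$, so we may assume that $n_1,n_2,n_3$ solve \eqref{one}. If two of them are new sites, then $\{n_1,n_2,n_3\}=\{K_1,K_2,K_3\}$ and the divisor is $d^2+\alpha-\la_d\ne0$. Otherwise $n_1=K_g$ and $n_4=K_h$, so that $n_2+n_3=K_h-K_g$ and $n_2n_3=1-K_g(K_h-K_g)$. The divisor is then $\cc N^{-2}$ times the number in (B3), up to $o(N^{-2})$.

\medskip\noindent\emph{Step 3.} The directions $\mathbf e_K-\mathbf e_{K'}$ lie in the hyperplane. So only $|k|<K_0$ and $k_{\rm new}=m\one$ with $m>0$ remain. Then
\[
D^0=m(d^2+\alpha)+\sum l_n\la_n,\qquad\sum l_nn=-md .
\]
Suppose that along a sequence $N\to\infty$ we have $D^0=0$ and the transversality constant tends to zero. We may assume that each site of $l$ is constant or tends to infinity; at least one tends to infinity. The sum of $l_n|n|\sqrt{n^2+2}$ over the constant sites must be an integer. All these square roots are irrational, so the sum is zero. Thus either there are no constant sites, or they contribute $\mathbf e_n-\mathbf e_{-n}$ to $l$. The second case requires $(md+2n)^2=md^2+O(1)$, which is impossible.

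So all sites tend to infinity. The direction $(1,\frac23,\frac23,\frac23)$ then forces $\sum l_n=-m$, and $D^0=0$ forces $\sum l_nn^2=-md^2$. For $|l|\le3$ these equations and the momentum give $l=-m\mathbf e_d$. But then $D^0=m(d^2+\alpha-\la_d)\ne0$, a contradiction.

\medskip
This yields a torus with all the required properties except possibly $\Gamma\ne0$. To compute $\Gamma$ we give the three new angles a strip of width $\frac1{100}\log\frac1\de$ and take $r=\de^{2/100}$. On this domain $\mathcal Q/r^2=O(\de^{1/100})$ and the remainder in \eqref{param} is $O(\de^{3-5/100})=o(\de^2r^4)$. So Theorem \ref{KAM} and Step 5 still apply. Up to a constant phase,
\[
U=e^{-i\theta_0}\Big(\sqrt{\rho_0}+\sum_{k\in\Z^3\setminus0}v_ke^{-i\sum k_g(\theta_{K_g}-\theta_0)}\Big),\qquad\rho_0=\rho+o(1),\quad|v_k|\le C\de^{1/2+|k|/101}.
\]
Moreover $|v_{\mathbf e_g}|\asymp\de$ and $v_{-\mathbf e_g}=O(\de N^{-2})$. The function $p=\lim P_n$ is $O(\de^{-1}r^{-1})$ on the wide strip and has momentum zero. By (B1) it is constant up to $o(\de^3)$.

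Put $j=k\cdot K$ and $k\cdot\la=\sum k_g\la_{K_g}$. Up to $o(1)$ in the coefficients, \eqref{conj} reads
\[
(k\cdot\la-j^2-\alpha)v_k-\alpha\bar v_{-k}=F_k,\qquad-(k\cdot\la+j^2+\alpha)\bar v_{-k}-\alpha v_k=\bar F_{-k},
\]
where $F$ is at least quadratic in $v$. The determinant is $\la_j^2-(k\cdot\la)^2$. It has size $N^4$ in the cases of (B2), and it equals $-\alpha^2$ for $k=\pm\one$.

A bound $v_k=O(\de^{\min(|k|,b)})$ with $b\le\frac72$ therefore implies the same bound with $b+\frac12$. Starting from $b=\frac12$ we reach $b=4$. For $\de$ small, it follows that $|v_k|\le C\de^2N^{-2}$ when $|k|=2$, with $C$ independent of $N$. Hence $F_{-\one}=O(\de^3)$ and
\[
F_\one=(q+1)q(q-1)\rho^{q-1}v_{\mathbf e_1}v_{\mathbf e_2}v_{\mathbf e_3}+O(\de^3N^{-2}).
\]
Since $q\ge2$, we have $|F_\one|\asymp\de^3$. The system for $k=\one$ now gives $v_{-\one}=O(\de^3)$ and $v_\one=2d^2\alpha^{-2}F_\one+O(\de^3)$. Thus $|\Gamma|=q^2(q+1)\rho^{q-1}|v_\one|+O(\de^3)\ge cN^2\de^3>0$.
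\end{proof}

\section{The resonant model}\label{sec:model}

For a finite set $\Lambda\subset\Z^2$ consider the real system
\begin{equation}\label{model}
\frac{da_n}{d\tau}=\sum_{\substack{\{n',n''\}\subset\Lambda\\n'+n''=n,\ n'\perp n''}}a_{n'}a_{n''}-\sum_{\substack{n'\in\Lambda\\n'\perp n}}a_{n+n'}a_{n'},\qquad n\in\Lambda .
\end{equation}
We identify the set of points of $\Lambda$ on the horizontal axis with a set $\Lambda_0\subset\Z$.

\begin{prop}\label{lambda}
Let $s>1$ and $\eps>0$. There are a finite set $\Lambda$ and a solution $a(\tau)$, $\tau\ge0$, of \eqref{model} such that:
\begin{itemize}
\item[$(\Lambda1)$] Every $n\in\Lambda$ has $n_1\ne0$. For distinct $n,n'\in\Lambda$: if $n\perp n'$, then $n+n'\in\Lambda$; if $(n-n')\perp n'$, then $n-n'\in\Lambda$.
\item[$(\Lambda2)$] $\Lambda_0$ satisfies \eqref{spread}, and $j(j'-j)$ is not a square for distinct $j,j'\in\Lambda_0$.
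\item[$(\Lambda3)$] $a(\tau)$ converges exponentially to a limit $a^\infty$ whose support is exactly $\Lambda_0$.
\item[$(\Lambda4)$] For some positive $j_*\in\Lambda_0$ we have $\sum|n|^{2s}a_n(0)^2<\eps^2j_*^{2s}(a^\infty_{j_*})^2$.
\end{itemize}
\end{prop}

\subsection{The set $\Lambda$}

We use generations of rectangles with the combinatorics of \cite{CKSTT}. Each exchange across a rectangle passes through the projections of its corners, as in the last transfer described in \cite{C2}.

Fix $L$. The \emph{corners} of level $0$ are $n^0_\iota=(r_\iota,0)$, $\iota\in\{0,1\}^L$. A \emph{family} of level $g\in\{1,\dots,L\}$ is a pair $\{\iota,\iota'\}$ differing only in the $g$-th digit. Each family has its own slope $t$. Let $\pi$ be the orthogonal projection on $\R(1,t)$ and $\pi^\perp=1-\pi$. The family creates the following points, and those obtained by exchanging $\iota$ and $\iota'$:
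\[
\mathsf x_\iota=\pi n^{g-1}_\iota,\qquad\mathsf y_\iota=\pi^\perp n^{g-1}_\iota,\qquad n^g_\iota=\mathsf x_\iota+\mathsf y_{\iota'} .
\]
If $g\ge2$ it also creates
\[
\mathsf z_\iota=\big(n^{g-1}_\iota\cdot(1,t),0\big),\qquad\mathsf v_\iota=\pi^\perp\mathsf z_\iota,\qquad\mathsf w_\iota=\mathsf x_\iota+\mathsf v_{\iota'} .
\]
Note that $\mathsf z_\iota=\mathsf x_\iota+\mathsf v_\iota$. Finally we add three free axial points $(r_i',0)$.

We claim that for generic parameters all these points are distinct, and that the only relations as in $(\Lambda1)$ are those between an $\mathsf x$, a $\mathsf y$ or $\mathsf v$ of the same family, and their sum. We must check that no other relation holds identically. For generic slopes, a corner of level at least $1$ is a linear function of $r$ onto $\R^2$, and the two old corners of a family depend on disjoint sets of variables. No point has first component identically zero. The axial points are the $n^0$, the $\mathsf z$ and the free points.

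Consider first the points of one family, including its two old corners. In the frame of $\pi,\pi^\perp$ they form the set $\{0,X,X'\}\times\{0,Y,Y',-tX,-tX'\}$ without the origin, where $X,X',Y,Y',t$ are independent. For $g=1$ one omits $Y,Y'$. A relation $n\cdot n'=0$ or $(n-n')\cdot n'=0$ holds identically only if both of its summands vanish. This gives exactly the listed relations.

Next let $n$ be created by a family, and let $n'$ be a point of no higher level that does not belong to that family. Then $n'$ does not depend on the slope $t$. An equality or a relation confines $n$ to a non-horizontal line or to the circle with diameter $[0,n']$. As $t$ varies:
\begin{itemize}
\item $\mathsf x_\iota$ and $\mathsf y_\iota$ describe the circle with diameter $[0,n_\iota^{g-1}]$, and $n'\ne n_\iota^{g-1}$;
\item $n^g_\iota$ describes the circle with diameter $[n^{g-1}_\iota,n^{g-1}_{\iota'}]$, which misses the origin;
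\item $\mathsf z_\iota$ describes the horizontal axis;
\item $\mathsf v_\iota$ and $\mathsf w_\iota$ describe unbounded curves with bounded nonconstant second component.
\end{itemize}
Two distinct nonzero axial points satisfy no relation. This proves the claim.

Now take $r_0=1$ and all other $r_\iota=0$, and let each line make an angle $\pi/4$ with the nonzero old corner, if there is one. Then $|n^L_\iota|=2^{-L/2}$ for all $\iota$. Hence
\begin{equation}\label{drop}
\sum_\iota|n^L_\iota|^{2s}<2\cdot2^{L(1-s)}r_0^{2s}
\end{equation}
on a nonempty open set of parameters. If the three $r_i'$ are large and nearly equal, \eqref{spread} holds as well.

Fix generic rational slopes in this set. The axial points are then pairwise non-proportional linear forms in $(r,r')$. To each ordered pair $j,j'$ of them assign a different large prime, and require that $j$ have valuation $1$ and $j'-j$ valuation $0$ at that prime. By weak approximation these conditions hold for a dense set of rational $(r,r')$. Take a generic one and clear denominators. This gives $(\Lambda1)$ and $(\Lambda2)$.

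\subsection{Dynamics of the resonant model}

In this subsection we use the reversed time $t=-\tau$. The three free points have small constant nonzero amplitudes. At level $g$ we give to the points of type $n^g,\mathsf x,\mathsf y,\mathsf v,\mathsf z,\mathsf w$ the respective amplitudes
\[
(-1)^gR_g,\quad X_g,\quad(-1)^{g-1}Y_g,\quad Z_g,\quad\tfrac12(M_g+\eps_g),\quad\tfrac12(M_g-\eps_g),
\]
with small constants $\eps_g>0$. System \eqref{model} becomes
\begin{equation}\label{toda}
\begin{aligned}
\dot R_g&=X_gY_g-X_{g+1}Y_{g+1},&\dot X_g&=(R_{g-1}-R_g)Y_g+M_gZ_g,&\dot Y_g&=(R_{g-1}-R_g)X_g,\\
\dot Z_g&=M_gX_g,&\dot M_g&=-2X_gZ_g,
\end{aligned}
\end{equation}
where absent variables are zero. Let $\mathcal S_g$ be this system for $R_g,\dots,R_L$ and the levels $h>g$, with $Z_{g+1}=M_{g+1}=0$ and $X_{g+1}=Y_{g+1}$. We need an orbit of $\mathcal S_0$.

For any times $t_h$, the system $\mathcal S_g$ has the \emph{reference solution} with $R_g=1$,
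\[
X_h=Z_h=\frac{\eps_h}{\sqrt2\cosh\eps_h(t-t_h)},\qquad M_h=-\eps_h\tanh\eps_h(t-t_h)\qquad(h\ge g+2),
\]
and all other variables zero. Apart from the equation for $X_{g+1}=Y_{g+1}$, the linearized system along it has coefficients $O(\max\eps_h)$. So a contraction argument from $t=-\infty$ gives, for each $\mu>0$, a unique solution such that as $t\to-\infty$
\begin{equation}\label{fiber}
X_{g+1}=\mu e^t(1+O(e^{2t})),\qquad\text{the other variables differ from the reference by }O(e^{2t}).
\end{equation}
The bounds are uniform in $t_h$ and in small $\eps_h$. Along this solution
\begin{equation}\label{integrals}
\sum R_h=1,\qquad\sum R_h^2+\sum Y_h^2=1,\qquad X_h^2=Y_h^2+Z_h^2,\qquad M_h^2+2Z_h^2=\eps_h^2\quad(h\ge g+2).
\end{equation}

\begin{lem}\label{orbit}
For every $g<L$ and $\eta>0$, some solution \eqref{fiber} of $\mathcal S_g$ with all $\eps_h<\eta$ passes within $\eta$ of the point where $R_L=1$ and all other variables vanish.
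\end{lem}

\begin{proof}
For $g=L-1$ take
\begin{equation}\label{swap}
R_g=\tfrac12(1-\tanh t),\qquad R_{g+1}=\tfrac12(1+\tanh t),\qquad X_{g+1}=Y_{g+1}=(\sqrt2\cosh t)^{-1}.
\end{equation}
Let now $\mathbf a$ be a solution of $\mathcal S_g$ as in the statement, shifted in time so that $\mu=1$. Put $\eps_{g+1}=\epsilon$ and $T=\log(2\sqrt2/\epsilon)$. Consider the solution of $\mathcal S_{g-1}$ with $\mu=\sqrt2$, with $t_{g+1}=0$, and with the times of $\mathbf a$ increased by $T$. We show that its translate by $T$ converges to $\mathbf a$ locally uniformly as $\epsilon\to0$, the extra variables tending to zero.

On every half-line $t\le t_0$, the triple $(R_{g-1},R_g,X_g)$ converges to the right-hand sides of \eqref{swap}. We claim that, for a large constant $T_0$ and all $t\le T-T_0$,
\begin{equation}\label{boot}
|X_{g+1}Y_{g+1}|\le C\epsilon^2e^{2t}.
\end{equation}
For $t\le0$ this follows from $X_{g+1}=O(\epsilon)$ and $R_g-R_{g+1}=O(e^{2t})$.

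As long as \eqref{boot} holds, Gronwall's lemma shows that the $R_h$ with $h>g$, and the levels beyond $g+1$, differ from the reference by $O(\epsilon^2e^{2t})$. By \eqref{integrals}, $X_g^2=2R_{g-1}R_g+O(\epsilon^2e^{2t})$. Since $R_{g-1}$ decreases, $X_g=O(e^{-t/2})$, and so $|R_g-1|\le C(e^{-t}+\epsilon^2e^{2t})$ for $t\ge0$.

The sum $\Sigma=X_{g+1}+Y_{g+1}$ solves $\dot\Sigma=(R_g-R_{g+1})\Sigma+O(\epsilon^2)$. Integrating from a large negative time, we get for $0\le t\le T-T_0$
\[
\Sigma=\frac\epsilon{\sqrt2}\sqrt{1+e^{2t}}\,\exp\big(O(\epsilon^2e^{2t})+o(1)\big),\qquad X_{g+1}-Y_{g+1}=Z_{g+1}^2/\Sigma=O(\epsilon).
\]
For large $T_0$ this closes the continuity argument for \eqref{boot}. It also shows that every limit of the translates solves $\mathcal S_g$ and satisfies \eqref{fiber} with $\mu=1$ and with the reference of $\mathbf a$. By uniqueness the limit is $\mathbf a$.
\end{proof}

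To finish the proof of Proposition \ref{lambda}, choose $L$ large, then $\Lambda$, and then apply Lemma \ref{orbit} with $g=0$ and $\eta$ small. Let $\tau=0$ be the time given by the lemma. Then $(\Lambda3)$ follows from \eqref{fiber}, and $(\Lambda4)$ from \eqref{drop} with $j_*=r_0$. \qed

\section{Transfer of energy to a new torus}\label{sec:transfer}

Fix $1<\sigma<s<2$.

\begin{prop}\label{transfer}
Let $\TT$ be admissible and let $u_0(t)$ be a solution on $\TT$. There is $M=M(\TT)$ such that the following holds for every $\eps>0$ and all large $N$. There are an admissible torus $\TT'$, a solution $u'$ on $\TT'$, and an $H^2$ solution $u$ of \eqref{NLS} with Fourier support in $\Z\times N\Z$, such that:
\begin{itemize}
\item[(i)] $\|u(0)-u_0(0)\|_{H^s}<\eps$, and $\|u(t)\|_{H^s}\le M(1+t)$ for $t\ge0$.
\item[(ii)] $\TT'$ lies within $\eps$ of $\TT$ in $H^\sigma$, $\ \sup_{t\ge0}\|u-u'\|_{H^\sigma}<\eps$, and $u-u'$ decays exponentially in $H^2$.
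\item[(iii)] For some integer $K\ge N$, every $v\in\TT'$ satisfies $K^s|\hat v(K,0)|\ge2$.
\end{itemize}
\end{prop}

Put $\zeta=i/\bar\Gamma$ and $\de=N^{-s}$. Take $\Lambda$ and $a$ from Proposition \ref{lambda}. By the symmetry $a\mapsto ca(c\,\cdot)$ we may assume that
\begin{equation}\label{normal}
|\zeta|\,j_*^s|a^\infty_{j_*}|=3,\qquad|\zeta|^2\sum|n|^{2s}a_n(0)^2<\eps^2/4 .
\end{equation}
Let $\TT'$ be given by Proposition \ref{add} with $I_j=|\zeta a^\infty_j|^2$. Then (iii) and the first part of (ii) follow from \eqref{newtorus} and Lemma \ref{high}.

For functions with Fourier support in $\Z\times N\Z$ put $\|v\|_b=\|\av{n/N}^b\hat v\|_{\ell^2}$ and $|v|_*=\|\av{n/N}^2\hat v\|_{\ell^1}$. Uniformly in $N$,
\begin{equation}\label{products}
\|vv'\|_b\le C|v|_*\|v'\|_b\quad(0\le b\le2),\qquad\|vv'\|_2\le CN^{1/2}\|v\|_2\|v'\|_2 .
\end{equation}
A harmonic $k$ of $\TT'$ has momentum $O(N|k|)$, so the error $o(\de)$ in \eqref{newtorus} is also $o(\de)$ in the norm $|\cdot|_*$.

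\subsection{The transverse linearized equation}

Given Lipschitz functions $\theta(t)$ and $\phi_j(t)$, $j\in\Lambda_0$, put
\[
\mathcal Z=\de\zeta p(\theta)e^{-ik_*\cdot\theta}\sum_{j\in\Lambda_0}a_j^\infty e^{i(Njx_1-N^2j^2t-\phi_j)} .
\]
Evaluate $V,W,G$ and $\partial_{\bar u}W$ at $U(\theta(t))$, and define
\[
\mathcal Lv=-\Delta v+(V+\bar G\mathcal Z+G\bar{\mathcal Z})v+(W+G\mathcal Z+\partial_{\bar u}W\,\bar{\mathcal Z})\bar v .
\]
Let $\mu=\min_{j\in\Lambda_0}|a_j^\infty|$.

\begin{lem}\label{linear}
Let $0<\la<\mu$. There are $\eta_0,C>0$ such that the following holds for large $N$ if $|\dot\theta-\omega|+\sum|\dot\phi_j|\le\eta_0\de$. Consider $i\dot v=\mathcal Lv+F$ on functions with zero mean in $x_2$, and let $0\le b\le2$.
\begin{itemize}
\item[(i)] The propagator from $t'$ to $t$ has norm at most $Ce^{C\de|t-t'|}$ in $\|\cdot\|_b$.
\item[(ii)] There is a real-linear map $h(t)$ onto a fixed finite-dimensional space, depending continuously on $t$ and on the angles $\theta(t),\phi_j(t)$, with the following property. Given $t_0$, $h_0$ and $F$, there is a unique solution on $[t_0,\infty)$ with $h(t_0)v(t_0)=h_0$ and $\|v\|_b=O(e^{-\la\de t})$, provided the right-hand side below is finite. It satisfies
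\[
\sup_te^{\la\de(t-t_0)}\|v(t)\|_b\le C|h_0|+\frac C\de\sup_te^{\la\de(t-t_0)}\int_t^{t+1}\|F\|_b .
\]
\end{itemize}
\end{lem}

\begin{proof}
Replace $v$ by $\zeta pe^{-ik_*\cdot\theta}v$. Since $k_*\cdot\omega=\Omega_\infty$, the equation becomes
\begin{equation}\label{gauged}
i\dot v=-\Delta v+V^\perp v+W_0\bar v+V_1v+W_1\bar v+O(\eta_0\de)v+F .
\end{equation}
Here $W_0$ is a function of $\theta$. The functions $V_1$ (which is real) and $W_1$ are sums of terms $\de e^{\pm i(Njx_1-N^2j^2t-\phi_j)}$ times functions of $\theta$. All these functions of $\theta$ are analytic and have charge zero. In $W_1$ the coefficient with the plus sign has average $\bar\zeta\Gamma a_j^\infty=-ia_j^\infty$.

Let $I$ be an interval of length at most $1/\de$, and put $m=\sup_I\|v\|_0$ and $\mathsf f=\int_I\|F\|_0$. In this proof $o(1)$ denotes a quantity that is small for $\eta_0$ small and $N$ large.

\medskip\noindent\emph{Two averaging rules.} Put $v_n=e^{i|n|^2t}\hat v(n)$. The derivative of $(v_n)$ is bounded in $\ell^2$ by $Cm+\|F\|_0$. So for a term carrying an oscillation $e^{iEt}$, $E\ne0$, an integration by parts gains a factor $C\av k/|E|$, where $k$ is its harmonic in $\theta$.

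If $|n_1|\ge cN$ and $|n|\le CN$, pair \eqref{gauged} with $g_{n_1}e^{i(n\cdot x-|n|^2t)}$. Use \eqref{quasi}, the first rule for $W_0$, and $N^{-2}\ll\de$. This shows that, up to $O(m/N)$, the coefficient $v_n$ is a function with derivative $O(\de m+\|F\|_0)$. For terms of size $\de$ involving only such modes we may therefore integrate by parts against $e^{i(Et-k\cdot\theta)}$, for any fixed $(E,k)\ne0$. Indeed $E\ne k\cdot\omega$ by (A4).

\medskip\noindent\emph{The $L^2$ norm.} Only $W_0$, $W_1$, $F$ and the term $O(\eta_0\de)v$ contribute to the derivative of $\|v\|_0^2$. Since $|n_2|\ge N$, the term with $W_0$ has $|E|\ge N^2$ and contributes $o(m^2)+O(m\mathsf f)$.

In the term with $W_1$ we may fix the harmonic $k$, since the series converges uniformly. By the first rule, the pairs $(n,n')$ with $|E|\ge E_0$ contribute $O(m^2/E_0+m\mathsf f)$. The other pairs are bounded in number, and they have $|n_1|,|n_1'|\asymp N$. By the second rule only $k=0$, $E=0$ survives. This means
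\begin{equation}\label{thales}
n+n'=(Nj,0),\qquad n\perp n',\qquad j\in\Lambda_0 .
\end{equation}
These \emph{resonant pairs} are the $N$-fold dilates of finitely many fixed pairs, and they are disjoint.

\medskip\noindent\emph{The resonant pairs.} Let $n$ be as in \eqref{thales}, and apply the two rules to the equation for $v_n$. The terms from $V_1$ have $|E|\asymp N^2$ unless $n_1\in N\Lambda_0$, which is excluded by $(\Lambda2)$. The terms from $W_1$ have $|E|\ge cN$ unless they involve $n'$. Hence, for $t_1,t_2\in I$,
\begin{equation}\label{pair}
v_n(t_2)-v_n(t_1)=-\de a_j^\infty\int_{t_1}^{t_2}e^{-i\phi_j}\bar v_{n'}\,dt+o(m)+O(\mathsf f).
\end{equation}
These equations account for the surviving terms in the $L^2$ norm. So the squared norm of the remaining modes is constant on $I$ up to $o(m^2)+O(m\mathsf f)$. This gives (i) for $b=0$.

Multiply one mode of each pair by $e^{i\phi_j}$. Up to the same errors, \eqref{pair} becomes a symmetric autonomous system with eigenvalues $\pm\de|a_j^\infty|$. Let $hv$ be the component of $v$ in its contracting space, and let $v^\flat$ be the rest of $v$. For $I=[t,t+1/\de]$ and any $\epsilon>0$ we obtain, for $\eta_0$ small and $N$ large,
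\[
|hv(t+1/\de)|\le e^{-\mu}|hv(t)|+\epsilon m+C_\epsilon\mathsf f,\qquad\|v^\flat(t)\|_0\le\|v^\flat(t+1/\de)\|_0+\epsilon m+C_\epsilon\mathsf f .
\]
Summing these inequalities gives the estimate in (ii), with $b=0$, for solutions that decay as stated. It also gives it for solutions on $[t_0,T]$ with $v^\flat(T)=0$. For the latter, the affine map $hv(T)\mapsto hv(t_0)$ is therefore injective, hence onto. Letting $T\to\infty$ gives existence.

\medskip\noindent\emph{Higher norms.} Put $\tilde v=-iN^{-2}(-\Delta v+V^\perp v+W_0\bar v)$, so that $\|v\|_2\asymp\|v\|_0+\|\tilde v\|_0$. The time derivatives of $V^\perp$ and $W_0$ are bounded. Hence $\tilde v$ solves \eqref{gauged} with $W_1$ replaced by $-W_1$, and with a forcing of size $O(\|F\|_2+\de\|v\|_1)$. Its resonant modes are bounded by $C\|v\|_0$, and $\|v\|_1\le\epsilon\|v\|_2+C_\epsilon\|v\|_0$. The computation of the $L^2$ norm thus gives
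\[
\|\tilde v(t)\|_0\le\|\tilde v(t+1/\de)\|_0+\epsilon\sup_I\|v\|_2+C_\epsilon\Big(m+\int_I\|F\|_2\Big),
\]
and the same with the two times replaced by any two points of $I$. This proves the case $b=2$.

For $0<b<2$, apply the cases $b=0,2$ with two exponents on either side of $\la$, and interpolate the operators that map an impulse at time $t'$ to the solution at time $t$.
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}

Write $u=\Phi(\theta,y,z)+w$, where $\Phi$ is the chart of $\TT$ and $w$ has zero mean in $x_2$. Let $\Pi_0$ denote the mean in $x_2$. Equation \eqref{NLS} becomes
\begin{equation}\label{coupled}
\begin{aligned}
i\dot w&=-\Delta w+(1-\Pi_0)f(\Phi+w),\\
(\dot\theta,\dot y,\dot z)&=X_{H\circ\Phi}+(D\Phi)^{-1}\big(-i\,\Pi_0[f(\Phi+w)-f(\Phi)]\big).
\end{aligned}
\end{equation}
Let $u_0(0)=U(\theta^0)$. By \eqref{newtorus} we can choose the solution $u'=\Phi(\theta^*,y^*,z^*)$ on $\TT'$ so that $\theta^*(0)=\theta^0+o(1)$, $\dot\theta^*=\omega+O(\de^2)$, $y^*=O(\de^2)$ and
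\[
z^*=\de\zeta e^{-ik_*\cdot\theta^*}\sum_{j\in\Lambda_0}a_j^\infty e^{-i(N^2j^2t+\phi_j)}\mathbf e_{Nj}+o(\de).
\]
Here $\phi_j=(\omega'_{Nj}-N^2j^2-k_*\cdot\omega')t$, so that $\dot\phi_j=O(N^{-2})=o(\de)$.

\medskip\noindent\emph{The approximate solution.} Put $\tau=\de t$. Fix $\la>0$ such that $2\la$ is less than $\mu$ and less than the rate of convergence of $a$. As functions of $t$ and of the \emph{true} angle $\theta$, define
\begin{align*}
z^a&=\de\zeta e^{-ik_*\cdot\theta}\sum_{j\in\Lambda_0}(a_j(\tau)-a_j^\infty)e^{-iN^2j^2t}\mathbf e_{Nj},\\
w^a&=\de\zeta pe^{-ik_*\cdot\theta}\sum_{n\in\Lambda\setminus\Lambda_0}a_n(\tau)g_{Nn_1}e^{i(Nn\cdot x-N^2|n|^2t)} .
\end{align*}
Insert $z^*+z^a$ and $w^a$ in \eqref{coupled} and subtract the equations for $u'$. We call a defect \emph{negligible} if it is $o(\de^2)e^{-\la\tau}$. The errors $O(\de N^{-2})$ coming from \eqref{quasi} and Lemma \ref{high} are negligible. So are the cubic terms, the effect of the phases $\phi_j$, and the harmonics with $|k|>(\log N)^2$.

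The remaining terms are $W\bar w^a$ and products of two waves. We factor out $pe^{-ik_*\cdot\theta}$ in the $w$ equation and $e^{-ik_*\cdot\theta}$ in the $z$ equation. Each term is then a single Fourier mode $n$, times $e^{-i(Et+k\cdot\theta)}$ with $E\in\Z$, times a decaying function of $\tau$. In the $y$ equation we set $n=0$. By $(\Lambda1)$, each term that is not negligible falls into one of three cases.
\begin{itemize}
\item $|E-|n|^2|\ge N^{1/2}$. We remove the term by a corrector, obtained by dividing it by this number. The new defect has the size of the corrector and is negligible. The term $W\bar w^a$, of size $\de$, has a divisor of size $N^2$ and is removed in the same way.
\item $n\in N\Lambda$, $E=|n|^2$, and $k$ has momentum zero. Up to negligible errors, the terms with $k=0$ come from the quadratic part $\frac12\bar Gv^2+G|v|^2$ of $f(U+v)$, with coefficients $\bar\Gamma$ and $\Gamma$. Since $-i\zeta\bar\Gamma=1$ and $-i\bar\zeta\Gamma=-1$, they reproduce \eqref{model} and cancel the derivative of $a$. We remove the terms with $k\ne0$ by dividing by $k\cdot\omega$, using (M). In the $w$ equation we include the factor $g_{n_1}$ in the corrector, and remove the resulting term with $W$ as in the first case.
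\item The term is the product of a wave with its own conjugate. It then acts only on the axial variables. In the $z$ equation its divisor is one of those in (M) with $|l|=1$. In the $y$ equation these terms add up to $-\de^2|\zeta|^2\sum_{n\notin\Lambda_0}a_n^2\,\partial_\theta\VV_0$, which has zero average. We remove both using (M).
\end{itemize}
We obtain correctors $y^c,z^c,w^c$, which are $O(\de^2)e^{-\la\tau}$ in $|\cdot|_*$ together with their $\theta$ derivatives. The $\theta$ equation needs no corrector.

\medskip\noindent\emph{The equations for the error.} Set
\[
\theta=\theta^*+\vartheta,\qquad y=y^*+y^c+\de\mathbf y,\qquad z=z^*+z^a+z^c+\de\mathbf z,\qquad w=w^a+w^c+\de\mathbf w .
\]
Let $\varpi=\exp(-\la\tau+M_0(\tau_0-\tau)_+)$, with $\tau_0,M_0$ to be chosen. Consider the convex set $\mathcal B$ of errors such that, for all $t\ge0$,
\[
|\vartheta|+\de^{-1}|\dot\vartheta|+|\mathbf y|+\|\mathbf z\|_2+\|\mathbf w\|_2+\int_t^{t+1}\|(i\partial_t+\Delta)(\mathbf z,\mathbf w)\|_2\le\eta\varpi .
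\]
We assume $\eta\max\varpi<\eta_0/2$. On $\mathcal B$ the equations take the form
\begin{equation}\label{errors}
\dot{\mathbf y}=\de\rr,\qquad\dot\vartheta=\de A\mathbf y+O(\de^2\varpi),\qquad i\dot{\mathbf z}=\Omega\mathbf z+\de\,O(|\mathbf y|)+\de\rr,\qquad i\dot{\mathbf w}=\mathcal L\mathbf w+\de\rr,
\end{equation}
where each $\rr$ satisfies, with $C$ independent of $N,\tau_0,M_0,\eta$,
\begin{equation}\label{rem}
\int_t^{t+1}\|\rr\|_2\le\big(o(1)+C\eta e^{-\la\tau}+C\eta^2\varpi\big)\varpi .
\end{equation}
To see this, expand by Remark \ref{major}. Every term has at least one decaying factor, and the terms are of the following kinds.
\begin{enumerate}
\item The defects of the approximate solution give $o(1)$. So does the error $o(\de)$ in $z^*$.
\item Terms at least cubic in $(z,w)$ are $O(N\de^3\varpi)$ by \eqref{products}. They give $o(1)$, because $N\de\to0$.
\item By \eqref{NF}, the $y$ and $z$ components of $X_R$ have no term of weight two. Apart from terms of the other kinds, they contribute only $(B_n\cdot\de\mathbf y)z_n^*$. This is the term $O(|\mathbf y|)$.
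\item The other terms linear in the error, apart from $\Omega\mathbf z$ and $\mathcal L\mathbf w$, contain $z^a$, $w^a$, a corrector or $y^*$. They include $\dot\vartheta\cdot\partial_\theta z^a$ and $\dot\vartheta\cdot\partial_\theta w^a$. They give $C\eta e^{-\la\tau}+o(1)$.
\item Terms quadratic in the error give $C\eta^2\varpi$.
\end{enumerate}
The last assertion needs a proof when neither factor is $\vartheta$ or $\mathbf y$. Recall Zygmund's inequality $\|e^{it\partial_{x_1}^2}v\|_{L^4(\T_t\times\T)}\le C\|v\|_{L^2(\T)}$ \cite{Z}. Apply it to each vertical Fourier mode, and use the Leibniz rule and Young's inequality in $n_2\in N\Z$. This gives
\[
\int_0^1\|e^{it\Delta}v\cdot e^{it\Delta}v'\|_2\,dt\le C\|v\|_2\|v'\|_2
\]
uniformly in $N$, and the same with either factor conjugated. By Duhamel's formula the bound extends to $\mathbf z$ and $\mathbf w$, thanks to the last term in the definition of $\mathcal B$. It extends to $D_z\Phi(\theta,0,0)\mathbf z$ too. Indeed, this is an exponentially convergent sum of modulated bounded Fourier multipliers applied to $\mathbf z$ and $\bar{\mathbf z}$.

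\medskip\noindent\emph{The fixed point.} Given an element of $\mathcal B$, freeze $\mathcal L$ and the remainders in \eqref{errors}. Integrate the equation for $\mathbf y$ from $t=+\infty$. Insert the result in the equations for $\vartheta$ and $\mathbf z$, and integrate them from $+\infty$. Solve for $\mathbf w$ on $\tau\ge\tau_0$ by Lemma \ref{linear}(ii) with $h_0=0$, and continue to $\tau=0$ by Lemma \ref{linear}(i).

On $[0,\tau_0]$ the weight gains a factor $C/M_0$ in each integration. By \eqref{rem}, the new error satisfies the bound defining $\mathcal B$ with $\eta$ replaced by
\[
o(1)+C\eta\,(e^{-\la\tau_0}+M_0^{-1}+\eta\max\varpi).
\]
Choose $\tau_0$ and $M_0$ large, then $\eta$ as small as we wish, then $N$ large. We obtain a map of $\mathcal B$ to itself.

For fixed $N$, the image is bounded in $H^2$ with time derivatives bounded in $L^2$. So it is relatively compact for locally uniform convergence in $H^{3/2}$. The set $\mathcal B$ is closed in this topology. The map is continuous, because the linear equations pass to the limit and their decaying solutions are unique. The Schauder--Tychonoff theorem gives a fixed point, that is, a solution $u$ of \eqref{NLS}.

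The difference $u-u'$ decays exponentially in $H^2$. Its $H^\sigma$ norm is at most $C\eta\max\varpi+O(N^\sigma\de)$, which gives (ii). Since $\|v\|_{H^s}\le CN^s\|v\|_2$, we also have
\[
\|u(t)-U(\theta(t))\|_{H^s}\le|\zeta|\Big(\sum|n|^{2s}a_n(\tau)^2\Big)^{1/2}+C\eta\max\varpi+o(1).
\]
By \eqref{normal} this gives the first part of (i). We may assume $\eps<1$. The right-hand side is then at most $1$ on some interval $0\le\tau\le\tau_1$, and it is bounded for all $\tau$, independently of $N$. For large $N$ it is therefore at most $1+t$. This completes (i). \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Persistence of a transfer}

We call a solution on $[0,\infty)$ \emph{tempered} if $\|v(t)\|_{H^s}\le M(1+t)$ for some $M$. We write $v_m\Rightarrow v$ if $v_m(0)\to v(0)$ in $H^s$ and the $v_m$ are tempered with a common $M$. The convergence then holds in $H^s$, locally uniformly in time.

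\begin{lem}\label{persist}
Let $N,\TT',u',u$ be as in Proposition \ref{transfer}. There are $\eta,\la',C,t_0>0$ with the following property. To every tempered solution $v$ with Fourier support in $\Z\times N\Z$ and $\sup_t\mathrm{dist}_{H^\sigma}(v(t),\TT')<\eta$ one can assign a tempered solution $\RR v$, with Fourier support in the same lattice, so that:
\begin{itemize}
\item[(i)] $\RR u'=u$, and $\|\RR v(t)-v(t)\|_{H^\sigma}\le Ce^{-\la't}$ for $t\ge t_0$.
\item[(ii)] If $v_m\Rightarrow v$ within this class, then $\RR v_m\Rightarrow\RR v$, and $\RR v_m-v_m\to\RR v-v$ in $H^\sigma$ uniformly in $t\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Constants may now depend on $N$. Let $U'(\theta')$ parametrize $\TT'$. Define $\theta'(t)$ by applying to $v(t)$ a smooth retraction of an $H^{-1}$ neighborhood onto $\TT'$. Then $\|v-U'(\theta')\|_{H^\sigma}\le C\eta$. Also $|\dot\theta'-\omega'|\le C\eta$, because $\dot v$ is within $C\eta$ in $H^{-1}$ of the vector field on the torus.

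Linearize \eqref{NLS} at $U'(\theta'(t))$. The equation splits into an axial and a transverse part. In the chart of $\TT'$ the axial part is $\dot\vartheta=A'y$, $\dot y=0$, $i\dot z=\Omega'z$, up to a bounded operator of norm $O(\eta)$. It can be integrated from $+\infty$ with any fixed exponential weight, for $\eta$ small. By \eqref{newtorus}, the transverse part is the equation of Lemma \ref{linear}, up to an operator of norm $o(\de)$.

Fix $\la'$ smaller than $\mu\de/2$ and than the decay rate of $u-u'$, and comparable to $\de$. For each rate in $[\la'/3,\la']$ we obtain a bounded solution operator, in $H^\sigma$ and in $H^s$, with $h(t_0)$ prescribed.

The difference $e=\RR v-v$ must solve this linear equation with a forcing $F(v,e)$ that satisfies, for small $e$,
\[
\|F\|_{H^\sigma}\le C(\eta+\|e\|_{H^\sigma})\|e\|_{H^\sigma},\qquad\|F\|_{H^s}\le C(\eta+\|e\|_{H^\sigma})\|e\|_{H^s}+C(1+\|v\|_{H^s})\|e\|_{H^\sigma},
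\]
together with the corresponding difference estimates. We prescribe for $h(t_0)e(t_0)$ the value that it takes when $v=u'$ and $e=u-u'$. For $t_0$ large and $\eta$ small, the problem is a contraction in a small ball of the $H^\sigma$ space with rate $\la'$ on $[t_0,\infty)$. By the second estimate, the iterates are bounded in $H^s$ with rate $\la'/2$, in terms of $M$. We extend $v+e$ to $[0,t_0]$ by the flow. Uniqueness gives (i).

If $v_m\Rightarrow v$, the coefficients of the equation for $e$ converge locally uniformly, and they grow at most linearly in $H^s$. The difference estimates give $e_m\to e$, first in $H^\sigma$ with rate $\la'/2$ and then in $H^s$ with rate $\la'/3$. Continuity of the flow on $[0,t_0]$ gives (ii).
\end{proof}

\subsection{End of the proof}

Take an admissible torus $\TT_0$ from Proposition \ref{base} and a solution $u_0'$ on it whose datum is near the positive constant. Apply the Galilean transformation that makes $d=0$. It is an isomorphism of $H^s$ and shifts frequencies by a fixed amount, so it can be undone at the end.

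We construct admissible tori $\TT_j$, solutions $u_j'$ on them, integers $N_j$ with $N_{j-1}\mid N_j$, increasing integers $K_j$, and maps $\RR_j$ as in Lemma \ref{persist}, with constants $\eta_j$. Put
\[
v_j=\RR_1\cdots\RR_ju_j',\qquad e_i^j=\RR_i\cdots\RR_ju_j'-\RR_{i+1}\cdots\RR_ju_j'\quad(1\le i\le j).
\]
We require that
\begin{equation}\label{induction}
\|v_j(0)-v_{j-1}(0)\|_{H^s}<\eps_j,\qquad\sup_{v\in\TT_j}\mathrm{dist}_{H^\sigma}(v,\TT_{j-1})<\eps_j,\qquad\sup_{t\ge0}\|e_i^j\|_{H^\sigma}<\eps_i .
\end{equation}
The number $\eps_j$ is chosen before stage $j$. We take $\sum\eps_j$ as small as we wish, and $\eps_j<2^{-j-3}\min(\eta_i,K_i^{-s})$ for $1\le i<j$. By \eqref{induction}, the solution $u_j'+\sum_{i<l\le j}e_l^j$ then lies in the domain of $\RR_i$.

Suppose that stage $j$ is complete. Apply Proposition \ref{transfer} to $\TT_j$ and $u_j'$, with $\eps\to0$ and with $N$ a large multiple of $N_j$. The resulting solutions satisfy $u\Rightarrow u_j'$, and their $H^\sigma$ distance to $\TT_j$ tends to zero uniformly in time. Apply Lemma \ref{persist}(ii) to $\RR_j,\RR_{j-1},\dots,\RR_1$ in turn. For small $\eps$ each input belongs to the required domain, each difference converges uniformly to $e_i^j$, and $\RR_1\cdots\RR_ju\Rightarrow v_j$. Fix one such $\eps$, and let $\TT_{j+1},u'_{j+1},K_{j+1},\RR_{j+1}$ be the corresponding objects. Since $u=\RR_{j+1}u'_{j+1}$, the inequalities \eqref{induction} hold at stage $j+1$.

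The data $v_j(0)$ converge in $H^s$. Let $v$ be the solution issued from their limit. For $j\ge i$ we have $v_j=u_j'+\sum_{l\le j}e_l^j$. By \eqref{induction}, the function $u_j'+\sum_{l>i}e_l^j$ stays within $\frac14K_i^{-s}$ of $\TT_i$. By Lemma \ref{persist}(i) there is a time $T_i$, independent of $j$, such that $\sum_{l\le i}\|e_l^j(t)\|_{H^\sigma}\le\frac14K_i^{-s}$ for $t\ge T_i$. Proposition \ref{transfer}(iii) now gives
\[
K_i^s\,|\hat v_j(t,(K_i,0))|\ge\tfrac32\qquad\text{for }t\ge T_i,\ j\ge i .
\]
Letting $j\to\infty$ at fixed $t$ gives the same bound for $v$. Undo the Galilean transformation and discard finitely many indices. The resulting solution satisfies the last assertion of Theorem \ref{main}. Its squared $H^s$ norm at time $t$ is at least $\#\{i:T_i\le t\}$, which tends to infinity. \qed

\appendix
\section{The KAM theorem}\label{app}

The following is a variant of the theorems of Kuksin and P\"oschel \cite{KP,P}. It uses momentum conservation as in \cite{GY}, and conditions on the final frequencies as in \cite{BB}. We include a proof because we need constants that do not depend on the position of the sites.

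\begin{teor}\label{KAM}
Given $|S|$, $m_0$ and $\varsigma_0>0$, there are $\epsilon_0,C>0$ with the following property. For $\xi$ in a ball, let
\[
H=\omega(\xi)\cdot y+\sum\Omega_n(\xi)|z_n|^2+Q+P\qquad\text{on }D(\varsigma,r),\quad\varsigma_j\ge2\varsigma_0 .
\]
Assume that $\omega$ and all $\Omega_n$ are $M$-Lipschitz, that $\Omega_n-n^2$ is bounded, that $Q$ and $P$ are real analytic and invariant, and that $Q=O_3$. Put $\|F\|=\sup|F|+\gamma M^{-1}\mathrm{Lip}_\xi F$, and assume
\[
\|Q\|\le\epsilon_0\gamma r^2,\qquad\|P\|\le\epsilon\gamma r^2,\qquad\epsilon\le\epsilon_0 .
\]
Then there are $\omega^f,\Omega_n^f$, defined for all $\xi$, with $\|\omega^f-\omega\|,\|\Omega_n^f-\Omega_n\|\le C\epsilon\gamma$, such that the following holds. Suppose that $\xi$ satisfies
\[
|k\cdot\omega^f+l\cdot\Omega^f|\ge2\gamma\av k^{-m_0}
\]
for all $(k,l)\ne0$ of charge and momentum zero with $|l|\le2$. Then there is a symplectic map $\Psi:D(\varsigma-\varsigma_0,r/2)\to D(\varsigma,r)$, preserving charge and momentum, with
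\[
H\circ\Psi=\mathrm{const}+\omega^f\cdot y+\sum\Omega_n^f|z_n|^2+Q^f,\qquad Q^f=O_3,\qquad|Q^f-Q|\le C\epsilon\gamma r^2 .
\]
The $\theta$, $y$ and $z$ components of $\Psi-\mathrm{id}$ are $O(\epsilon)$, $O(\epsilon r^2)$ and $O(\epsilon r)$, and the first depends only on $\theta$.
\end{teor}

\begin{proof}
By scaling we take $\gamma=r=M=1$. At step $m$ we have $H=\mathcal N+Q+P$, with $\mathcal N=\omega\cdot y+\sum\Omega_n|z_n|^2$ and $\|P\|\le\epsilon_m$. We give up $2^{-m-1}\varsigma_0$ of the strip and $2^{-m-2}$ of the radius. Let $[F]$ be the part of $F$ of weight at most $2$ with $|k|\le L_m:=C2^m(m+|\log\epsilon_m|)$. For a function $E$ of this type, let $E_0$ be its part with $(k,l)=0$.

Let $\mathcal DE$ be the formal solution $F$ of $\{\mathcal N,F\}=E_0-E$, with each inverse divisor $1/D$ replaced by $\chi(D\av k^{m_0})/D$. Here $\chi$ is smooth and even, vanishes on $[-\frac12,\frac12]$, and equals $1$ outside $[-1,1]$. Thus $\mathcal D$ is defined for all $\xi$. Its multipliers and their Lipschitz constants are bounded by a power of $\av k$.

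The norm of a linear or quadratic form on $\ell^1$ is comparable to the supremum of its entries. For fixed $k$, momentum conservation leaves a bounded number of entries in a linear form, and in each column of a quadratic one. Hence $\mathcal DE$, and its vector field measured in $\ell^1$, are bounded by $C^{m+1}\|E\|$ on the smaller domain. The constant does not depend on the sites.

The bracket with $Q$ raises the weight. So the equation $E=[P+\{Q,\mathcal DE\}]$ can be solved successively in weights $0,1,2$, and $\|E\|\le C^{m+1}\epsilon_m$. Put $F=\mathcal DE$, and let $X^t$ be its flow. Write $P+\{Q,F\}=E+E'+E''$, where $E'$ has weight at most $2$ and $E''=O_3$. Define $\mathcal N_+=\mathcal N+E_0$, $Q_+=Q+E''$ and
\[
P_+=E'+\int_0^1\big\{P+(1-t)(E_0-E+\{Q,F\}),F\big\}\circ X^t\,dt .
\]
Cauchy's estimates give $\|P_+\|\le\epsilon_{m+1}:=C^{m+1}\epsilon_m^2$. The frequencies and $Q$ change by at most $C^{m+1}\epsilon_m$. So the scheme converges for all $\xi$, with the stated bounds.

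Let now $\xi$ satisfy the conditions on the final frequencies. For $|k|\le L_m$, the divisors at step $m$ differ from the final ones by at most $C^{m+1}\epsilon_mL_m\le\av k^{-m_0}$. Thus no cutoff is active, and $H\circ X^1=\mathcal N_++Q_++P_+$ at every step. The compositions of the maps $X^1$ converge to $\Psi$. Each $F$ has weight at most $2$, so the $\theta$ component of its flow depends only on $\theta$.
\end{proof}

\begin{thebibliography}{GHHMP}
\bibitem[BGL]{BGL} D. Bambusi, M. Guardia, B. Langella, \emph{Growth of Sobolev norm for NLS with a multiplicative potential}, arXiv:2612.26677.
\bibitem[BGR]{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.
\bibitem[BB]{BB} M. Berti, L. Biasco, \emph{Branching of Cantor manifolds of elliptic tori and applications to PDEs}, Comm. Math. Phys. 305 (2011).
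\bibitem[B]{B} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.
\bibitem[BGT]{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem[C1]{C1} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem[C2]{C2} X. Chen, \emph{A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
\bibitem[FGL]{FGL} E. Faou, L. Gauckler, C. Lubich, \emph{Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus}, Comm. Partial Differential Equations 38 (2013).
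\bibitem[GY]{GY} J. Geng, J. You, \emph{A KAM theorem for Hamiltonian partial differential equations in higher dimensional spaces}, Comm. Math. Phys. 262 (2006).
\bibitem[GHHMP]{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero, M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).
\bibitem[GHP]{GHP} M. Guardia, E. Haus, M. Procesi, \emph{Growth of Sobolev norms for the analytic NLS on $\T^2$}, Adv. Math. 301 (2016).
\bibitem[GK]{GK} M. Guardia, V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.
\bibitem[H]{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.
\bibitem[HPTV]{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.
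\bibitem[HP]{HP} E. Haus, M. Procesi, \emph{Growth of Sobolev norms for the quintic NLS on $\T^2$}, Anal. PDE 8 (2015).
\bibitem[KP]{KP} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).
\bibitem[P]{P} J. P\"oschel, \emph{A KAM-theorem for some nonlinear partial differential equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 23 (1996).
\bibitem[Z]{Z} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).
\end{thebibliography}
\end{document}
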